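# Entrywise Low-Rank Approximation at Arbitrary Rank via Unbiased Rounding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Entrywise $\ell_p$ low-rank approximation asks for a matrix $L$ of rank at most $k$ minimizing $\|A-L\|_p$. For $p\ne2$, the known algorithms that respect the rank bound either take time exponential in $k$ or lose a factor polynomial in $k$. For every $p\ge2$ we give an $O(p)$-approximation that runs in polynomial time for all $k$. For the Chebyshev norm $p=\infty$, the ratio is logarithmic in the size of $A$. We show that the ratio $O(p)$ is optimal up to an absolute constant.

For $0<p<2$ we show that no polynomial-time algorithm achieves ratio $k^{1/p-1/2-\varepsilon}$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Under this assumption, the problem has a polynomial-time constant-factor approximation for a finite $p>0$ exactly when $p\ge2$.

## 1 Introduction

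We determine for which $p$ entrywise low-rank approximation has a polynomial-time constant-factor approximation when the target rank is part of the input.

**Entrywise Low-Rank Approximation.** For $A\in\mathbb R^{n\times d}$ and an integer $k$, let
$$\mathrm{OPT}=\min_{\operatorname{rank}(L)\le k}\|A-L\|_p,\qquad \|X\|_p=\Big(\sum_{i,j}|X_{ij}|^p\Big)^{1/p}.$$
All ratios below refer to the norm, not its $p$-th power. The singular value decomposition (SVD) solves the case $p=2$.

For constant $k$ there are approximation schemes. Ban et al. [BBB+19] gave one for $0<p<2$, and Anderson, Bakshi and Hopkins [ABH26] gave one for even $p>2$. Both take time $(nd)^{\operatorname{poly}(k/\varepsilon)}$, which is superpolynomial as soon as $k$ grows.

Polynomial-time algorithms, beginning with [SWZ17, CGK+17], pay a polynomial in $k$ in the error or in the rank. For $p>2$, Woodruff and Yasuda [WY23] obtain ratio $O(k^{1/2-1/p})$ with output rank $O(k\log d)$. They also show that column selection cannot do much better when $p=\infty$. The known hardness for finite $p>2$ is only a constant [BBB+19].

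Our first result removes the dependence on $k$.

**Theorem 1.1.** *There is a randomized polynomial-time algorithm that, given $A\in\mathbb R^{n\times d}$, $k$ and $p\in[2,\infty]$, returns with probability $0.99$ a matrix $L$ of rank at most $k$ with*
$$\|A-L\|_p\le C\min\{p,\log(nd)\}\cdot\mathrm{OPT},$$
*where $C$ is an absolute constant.*

The case $p=\infty$ concerns the approximate rank $\operatorname{rank}_\varepsilon(A)$, the least rank of a matrix within entrywise distance $\varepsilon$ of $A$. Trying every $k$ yields an integer between $\operatorname{rank}_{C\varepsilon\log(nd)}(A)$ and $\operatorname{rank}_\varepsilon(A)$, for every real matrix $A$.

Averaging independent outputs gives nearly optimal error with rank linear in $k$.

**Theorem 1.2.** *For $p\in[2,\infty]$ and $\varepsilon\in(0,1)$, in time $\operatorname{poly}(nd/\varepsilon)$ one can find with probability $0.99$ a matrix of rank $O(k\min\{p,\log(nd)\}/\varepsilon^2)$ with error at most $(1+\varepsilon)\mathrm{OPT}$.*

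| Reference | Ratio | Output rank | Time |
|---|---|---|---|
| [CGK+17] | $k+1$ | $k$ | $d^k\operatorname{poly}(nd)$ |
| [BBB+19] | $3+\varepsilon$ | $k$ | $(nd)^{\operatorname{poly}(k/\varepsilon)}$ |
| [ABH26], even $p$ | $1+\varepsilon$ | $k$ | $(nd)^{\operatorname{poly}(k/\varepsilon)}$ |
| [WY23] | $O(k^{1/2-1/p})$ | $O(k\log d)$ | polynomial |
| [WY23] | $1+\varepsilon$ | $\widetilde O(k^{p/2-2/p+1}\log d/\varepsilon^{1+2/p})$ | polynomial |
| Theorem 1.1 | $O(p)$ | $k$ | polynomial |
| Theorem 1.2 | $1+\varepsilon$ | $O(pk/\varepsilon^2)$ | polynomial |

*Table 1: Algorithms for finite $p>2$.*

**Hardness of Approximation.** Let $\gamma_p=(\mathbb E|g|^p)^{1/p}$ for a standard Gaussian $g$, so that $\gamma_p^2=\Theta(p)$. Ban et al. proved hardness within $\gamma_p-\varepsilon$ for $p>2$. We square this bound, which matches Theorem 1.1 up to an absolute constant.

**Theorem 1.3.** *For fixed $2<p<\infty$ and $\varepsilon>0$, it is NP-hard to approximate $\mathrm{OPT}$ within $\gamma_p^2-\varepsilon$.*

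For $1<p<2$, hardness within every constant was known under the Small Set Expansion Hypothesis [BBB+19]. For $p=1$, Bhattiprolu [Bha26] recently ruled out ratio $2^{\log^{1-\varepsilon}n}$, assuming NP has no randomized quasipolynomial-time algorithms. For $p=0$, Cohen-Addad et al. [CFG+24] proved logarithmic NP-hardness. Our second main result is polynomial hardness throughout $0<p<2$.

**Theorem 1.4.** *Fix $0<p<2$ and $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial-time algorithm approximates $\mathrm{OPT}$ within $n^{1/p-1/2-\varepsilon}$ on $n\times n$ matrices with polynomially bounded integer entries. In particular, none achieves ratio $k^{1/p-1/2-\varepsilon}$.*

The SVD achieves ratio $n^{2/p-1}$, so the exponent is correct to within a factor of two for every such $p$. For $\ell_1$, the theorem shows that the polynomial loss in $k$ in [SWZ17, MW21] is unavoidable when the output has rank $k$. We do not determine the exact exponent for $p<2$, or the exact constant for $p>2$.

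**An Unbiased Rounding Lemma.** The algorithm rests on a way to round a fractional projector to a low-rank matrix. The error in each direction is bounded by a left factor times a right factor.

**Theorem 1.5 (Unbiased Rounding).** *Let $S$ be a finite set and let $\pi\in(0,1)^S$ sum to a positive integer $\ell$. Put*
$$\Pi=\operatorname{diag}(\pi),\qquad v_a=\pi_a(1-\pi_a),\qquad V=\sum_av_a,\qquad \|f\|_v^2=\sum_av_af_a^2 .$$
*In expected polynomial time one can sample a matrix $P$ of rank at most $\ell$ with $\mathbb EP=\Pi$ such that, for all $f,f'\in\mathbb R^S$ and $q\ge2$,*
$$\big(\mathbb E\,|f^\top(P-\Pi)f'|^q\big)^{1/q}\le O(q)\cdot\frac{\|f\|_v\|f'\|_v}{\sqrt V}.$$

## 2 Technical Overview

### 2.1 The Algorithm for $p\ge2$

**Searching for a Mean.** We look for a random rank-$k$ matrix $L$ whose mean $B$ is close to $A$ and whose entries fluctuate little. The matrix $B$ may have full rank.

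Given weights $u_i$ on rows and $w_j$ on columns, consider the least possible value of $\sum u_iw_j\operatorname{Var}(L_{ij})$ subject to $\mathbb EL=B$. Call it $\Phi$. It has a closed form in the singular values of the reweighted $B$: it is the squared spectral $k$-support norm [MPS16] minus the squared Frobenius norm. This formula appears in work on unbiased low-rank estimators [BGM+19] and on convex envelopes of rank [LO16, ACO17]. Our soft rank function also comes from [LO16].

**Cut, Reweight, or Round.** When $p\ge2$, Hölder's inequality bounds every suitably normalized weighted Frobenius norm by the $\ell_p$ norm. As a result, if $\Phi\gg\mathrm{OPT}^2$, its gradient separates $B$ from an optimal solution, and we move $B$ toward that solution.

If $\Phi$ is small, we know only a weighted average of the variances. Theorem 1.5 bounds the variance of entry $(i,j)$ by a multiple of $x_iy_j$, where $x$ and $y$ are proportional to the gradients of $\Phi$ in $u$ and $w$. So either these bounds give small $\ell_p$ error, or shifting weight to the offending rows or columns increases $\Phi$.

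The scheme follows the round-or-cut method of [CFLP00], and the reweighting is a change of density in the spirit of Maurey and Lewis. The closest algorithmic precedents are the roundings for subspace approximation [VVYZ07, DTV11], where the error in each row is Euclidean, and the random projection used by Lee and Shraibman [LS09] for approximate rank.

### 2.2 Hardness for $p<2$

When $p<2$, the $m\times m$ identity is cheaper than a random orthogonal matrix by a factor of order $m^{1/p-1/2}$. We turn this into a gap.

Starting from a bipartite graph, we place an independent $m\times m$ Gaussian block at each non-edge, add a multiple of the identity to every block, and invert. A biclique lets us lower the rank of the result with a very sparse change.

If there is no biclique, Gaussian integration by parts and concentration show that any one fixed change works with probability roughly $e^{-m^2}$. This is small enough for a union bound over all changes of small $\ell_p$ norm, as in counting arguments for matrix rigidity [Val77]. The integration by parts is a standard technique for block random matrices [HT05]. No PCP is used.

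## 3 Preliminaries

We write $\|X\|_F$ and $\|X\|_{\rm op}$ for the Frobenius and spectral norms, and $\|Y\|_{L^q}=(\mathbb E|Y|^q)^{1/q}$. The symbol $\lesssim$ hides an absolute constant. Padding with zeros does not change $\mathrm{OPT}$, so we take $A$ to be $n\times n$ and $1\le k<n$. For $p\ge2$ we have $\|X\|_p\le\|X\|_F\le n\|X\|_p$.

The algorithm is described with exact real arithmetic, SVDs and Gaussian samples. Remark 6.4 discusses precision.

The first three facts are standard; see [O'D14, Ver18, Led01].

**Fact 3.1 (Hypercontractivity).** Let $q\ge2$. A polynomial $Y$ of degree at most two in independent Gaussians satisfies $\|Y\|_{L^q}\le q\|Y\|_{L^2}$. A linear form in independent centered Gaussians or uniform signs satisfies $\|Y\|_{L^q}\le\sqrt q\,\|Y\|_{L^2}$.

**Fact 3.2 (Bernstein).** Let $Y_i$ be independent and centered, with $\|Y_i\|_{L^q}\le qb_i$ for all $q\ge2$. For an absolute $c>0$,
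$$\Pr\Big[\big|\textstyle\sum Y_i\big|>s\Big]\le2\exp\Big(-c\min\Big\{\frac{s^2}{\sum b_i^2},\frac s{\max b_i}\Big\}\Big).$$
Consequently $\|\sum Y_i\|_{L^q}\lesssim\sqrt{q\sum b_i^2}+q\max b_i$.

**Fact 3.3 (Gaussian concentration).** A $\Lambda$-Lipschitz function of a standard Gaussian vector lies at least $s$ below its median with probability at most $e^{-s^2/(2\Lambda^2)}$.

**Fact 3.4 (Krein–Krasnosel'skii–Milman [KKM48]).** If $X,Y$ are subspaces of a finite-dimensional normed space and $\dim X>\dim Y$, then some nonzero $x\in X$ has $\operatorname{dist}(x,Y)=\|x\|$.

## 4 A Potential Function for Row and Column Weights

### 4.1 Soft rank

Let $M=\sum_{a=1}^n\sigma_a\xi_a\zeta_a^\top$ be an SVD with $\sigma_1\ge\dots\ge\sigma_n$, and let $\pi_a=\min\{\sigma_a,1\}$. Define
$$F(M)=\sum_a(2\pi_a-\pi_a^2),\qquad G(M)=2\sum_a(1-\pi_a)\xi_a\zeta_a^\top .$$
The *soft rank* $F$ is nondecreasing in each singular value, and $F(M)\le\operatorname{rank}(M)$.

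**Lemma 4.1.** *For every matrix $\Delta$ and every diagonal matrix $H$,*
$$F(M+\Delta)\ge F(M)+\langle G(M),\Delta\rangle-\|\Delta\|_F^2,\tag{1}$$
$$F((I+H)M)\ge F(M)+2\sum_a\pi_a(1-\pi_a)\,\xi_a^\top H\xi_a-\|H\|_F^2.\tag{2}$$

*Proof.* A singular value $\sigma$ contributes $2\sigma$ to $F+\|\cdot\|_F^2$ if $\sigma\le1$, and $1+\sigma^2$ otherwise. In both cases the contribution is $\max_{z\ge1}(2z\sigma+1-z^2)$, attained at $z=\max\{\sigma,1\}$.

Put $z_a=\max\{\sigma_a,1\}$ and $Z=\sum z_a\xi_a\zeta_a^\top=M+G(M)/2$. By von Neumann's trace inequality, every $M'$ satisfies
$$F(M')+\|M'\|_F^2\ge\sum_a\big(2z_a\sigma_a(M')+1-z_a^2\big)\ge2\langle Z,M'\rangle+\sum_a(1-z_a^2),$$
with equality at $M'=M$. Taking $M'=M+\Delta$ and subtracting the equality gives (1).

For (2), let $M_0=\sum\pi_a\xi_a\zeta_a^\top$. This is $M$ multiplied on the right by a contraction, so $F((I+H)M)\ge F((I+H)M_0)$. The matrices $M_0$ and $M$ have the same $F$ and $G$. Apply (1) at $M_0$ with $\Delta=HM_0$, and use $\|HM_0\|_F\le\|H\|_F$. ∎

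### 4.2 The potential

Fix $p\in[2,\infty]$ and let $r$ be the Hölder dual of $p/2$. Weights lie in the convex set
$$\mathcal W=\{u\in\mathbb R^n:\ \|u\|_r\le1,\ u_i\ge1/(2n)\text{ for all }i\}.$$
For $u,w\in\mathcal W$, write $\widehat X=\operatorname{diag}(u)^{1/2}X\operatorname{diag}(w)^{1/2}$. The lower bound on the weights and Hölder's inequality give
$$\frac{\|X\|_F}{2n}\le\|\widehat X\|_F\le\|X\|_p.\tag{3}$$

A *state* is a triple $(B,u,w)$. Let $\widehat B=\sum s_a\xi_a\zeta_a^\top$ be an SVD, and define the truncation $T$ by $\widehat T=\sum_{a\le k}s_a\xi_a\zeta_a^\top$.

If $\operatorname{rank}(B)>k$, there is a unique $\tau>0$ for which the numbers $\pi_a=\min\{s_a/\tau,1\}$ sum to $k$. In that case define
$$v_a=\pi_a(1-\pi_a),\qquad V=\sum_av_a,\qquad\Phi=\tau^2V,$$
$$x_i=\frac1{u_i}\sum_av_a\xi_a(i)^2,\qquad y_j=\frac1{w_j}\sum_av_a\zeta_a(j)^2 .$$
Then
$$\langle u,x\rangle=\langle w,y\rangle=V,\qquad F(\widehat B/\tau)=k+V.\tag{4}$$

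**Lemma 4.2.** *If $\operatorname{rank}(B)>k$, then*
$$\Phi=\max_{\lambda>0}\lambda^2\big(F(\widehat B/\lambda)-k\big)\qquad\text{and}\qquad\|B-T\|_p\le2n\tau V.$$

*Proof.* The function being maximized equals $\sum_a[\lambda^2-(\lambda-s_a)_+^2]-k\lambda^2$. Its derivative is $2\lambda(\sum_a\min\{s_a/\lambda,1\}-k)$, which changes from positive to negative at $\tau$. By (4), the value there is $\Phi$.

Next let $\mu=\sum_{a>k}\pi_a=\sum_{a\le k}(1-\pi_a)$. Since $\pi$ is nonincreasing,
$$V\ge\pi_k\mu+(1-\pi_{k+1})\mu\ge\mu.$$
Also $\pi_{k+1}<1$, so $s_a=\tau\pi_a$ for $a>k$. Hence $\|\widehat B-\widehat T\|_F\le\tau\mu\le\tau V$, and (3) finishes the proof. ∎

## 5 Unbiased Rounding

In this section we prove Theorem 1.5. Let $\kappa\in(0,1/2]$ be a small absolute constant, fixed in Lemma 5.2. Split the indices into
$$S_1=\{a:\pi_a\ge1-\kappa\},\qquad S_0=S\setminus S_1.$$
Subscripts $0$ and $1$ on $\Pi$ and $f$ denote the corresponding restrictions. Put $c_a=\pi_a$ on $S_0$ and $c_a=1-\pi_a$ on $S_1$, and let $V_i=\sum_{a\in S_i}c_a$. Then $v_a\le c_a\le v_a/\kappa$, and
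$$z:=V_0-V_1=\ell-|S_1|$$
is an integer.

Our matrix $P$ will be symmetric. By polarization and scaling, it therefore suffices to prove
$$\|f^\top(P-\Pi)f\|_{L^q}\lesssim\frac q{\sqrt{V_0+V_1}}\qquad\text{whenever }\sum_ac_af_a^2\le1.\tag{5}$$
Below, $f$ is any such vector and $\tilde f=\Pi_1^{1/2}f_1$. The constructions do not depend on $f$.

### 5.1 Adding and dropping directions

**Lemma 5.1.** *For every integer $j\ge1$ one can sample a symmetric matrix $P_0(j)$ of rank at most $j$, with mean $\Pi_0$ and $\|f_0^\top(P_0(j)-\Pi_0)f_0\|_{L^q}\lesssim q/\sqrt j$.*

*Proof.* Average $j$ independent copies of $gg^\top$, where $g\sim N(0,\Pi_0)$. The quadratic form has variance at most $2/j$, and Fact 3.1 applies. ∎

To remove directions without bias, we erase one random subspace and double another.

**Lemma 5.2.** *Suppose $V_1\ge1$ and let $j=\lceil2V_1\rceil$. One can sample a symmetric matrix $P_1$ of rank $|S_1|-j$, with mean $\Pi_1$ and $\|f_1^\top(P_1-\Pi_1)f_1\|_{L^q}\lesssim q/\sqrt{V_1}$.*

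*Proof.* Let $\Gamma\in\mathbb R^{S_1\times2j}$ have independent entries, with those in row $a$ distributed as $N(0,c_a)$. For a unit vector $\theta$, the variable $\|\Gamma\theta\|_2^2-V_1$ has the law of $\sum_{a\in S_1}c_a(g_a^2-1)$ with independent standard Gaussians $g_a$. Since $c_a\le\kappa$, Fact 3.2 shows that its absolute value exceeds $V_1/4$ with probability at most $2e^{-c'V_1/\kappa}$.

Take a union bound over a $1/4$-net of the sphere, of size at most $9^{2j}\le9^{6V_1}$. For small enough $\kappa$, it shows that $\|\Gamma^\top\Gamma-V_1I\|_{\rm op}\le V_1/2$ with probability at least $1/2$. Sample $\Gamma$ conditioned on this event, by rejection.

The matrix $Q=\Gamma(\Gamma^\top\Gamma)^{-1/2}$ has orthonormal columns. Independently, let $J=O\operatorname{diag}(I_j,-I_j)O^\top$ with $O$ a Haar orthogonal matrix, and set
$$P_1=\Pi_1^{1/2}(I+QJQ^\top)\Pi_1^{1/2}.$$
Its kernel has dimension $j$. Its mean is $\Pi_1$ because $\mathbb EJ=0$.

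The error is $b^\top Jb$, where $b=Q^\top\tilde f$ satisfies $\|b\|_2^2\le(2/V_1)\|\Gamma^\top\tilde f\|_2^2$. Let $X,Y$ be independent $\chi^2_j$ variables. We use three observations.

- Before conditioning, $\|\Gamma^\top\tilde f\|_2^2$ has the law of $\alpha(X+Y)$ for some $\alpha\le1$. Conditioning at most doubles its $q$-th moment.
- Given $\Gamma$, the variable $b^\top Jb$ has the law of $\|b\|_2^2\,(X-Y)/(X+Y)$.
- The ratio $(X-Y)/(X+Y)$ is independent of $X+Y$.

Together with Fact 3.1, these give
$$\|b^\top Jb\|_{L^q}\le\frac4{V_1}\|X+Y\|_{L^q}\Big\|\frac{X-Y}{X+Y}\Big\|_{L^q}=\frac4{V_1}\|X-Y\|_{L^q}\le\frac{8q\sqrt j}{V_1}\lesssim\frac q{\sqrt{V_1}}.\qquad∎$$

### 5.2 Proof of Theorem 1.5

**Case 1: $V_0\ge2V_1$.** Here $z\ge(V_0+V_1)/3>0$. Take $P=\Pi_1\oplus P_0(z)$. Its rank is at most $|S_1|+z=\ell$, and Lemma 5.1 gives (5).

**Case 2: $V_0<2V_1$ and $V_1\ge1$.** With $j=\lceil2V_1\rceil$, take $P=P_1\oplus P_0(z+j)$. Its rank is at most $(|S_1|-j)+(z+j)=\ell$. We have $z+j\ge V_0+V_1$ and $3V_1\ge V_0+V_1$, so Lemmas 5.1 and 5.2 give (5).

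**Case 3: $V_0<2V_1$ and $V_1<1$.** Now $|z|\le V_1<1$. Hence $z=0$, $V_0=V_1$ and $|S_1|=\ell$.

Let $h\in\mathbb R^{S_1}$ be the unit vector with entries $\pm\sqrt{c_a/V_1}$ and independent uniform signs. Independently let $g\sim N(0,\Pi_0)$, and set
$$P=\begin{pmatrix}\Pi_1^{1/2}\\gh^\top\end{pmatrix}\begin{pmatrix}\Pi_1^{1/2}\\gh^\top\end{pmatrix}^{\!\top}.$$
This matrix has rank at most $\ell$ and mean $\Pi$. Moreover,
$$f^\top(P-\Pi)f=2\langle\tilde f,h\rangle\langle f_0,g\rangle+\big(\langle f_0,g\rangle^2-f_0^\top\Pi_0f_0\big).$$
By independence and Fact 3.1, the two terms have $L^q$ norms at most $2q/\sqrt{V_1}$ and $\sqrt2\,q$. Since $V_0+V_1=2V_1<2$, this gives (5). ∎

## 6 Polynomial-Time Approximation for $p\ge2$

Theorems 1.1 and 1.2 both follow from the next statement.

**Theorem 6.1.** *Let $p\in[2,\infty]$, $\varepsilon\in(0,1]$ and $t\ge\mathrm{OPT}>0$. Algorithm 1 stops after $O(n^{10}/\varepsilon^4)$ iterations and outputs a random matrix $L$ of rank at most $k$. There is a fixed nonnegative matrix $\rho$ such that, for all $i,j$ and $q\ge2$,*
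$$\|A-\mathbb EL\|_p\le(1+2\varepsilon)t,\qquad\|\rho\|_p\le17t,\qquad\|L_{ij}-\mathbb EL_{ij}\|_{L^q}\lesssim q\rho_{ij}.$$

> **Algorithm 1 (Cut, Reweight, or Round).**
>
> **Input:** $A,k,p,\varepsilon,t$.
>
> **Operations:** Set $B=A$, $u=w=\mathbf 1/n$ and $\delta=\varepsilon t/(8n^{3/2})$. Repeatedly perform the first step that applies, using the notation of Section 4.2 for the current state.
>
> 1. *Distance cut.* If $\|B-A\|_p>(1+\varepsilon)t$, choose $Z$ of dual norm $\|Z\|_{p^*}=1$ with $\langle Z,B-A\rangle=\|B-A\|_p$. Replace $B$ by $B-\delta Z$.
> 2. *Truncate.* If $\|B-T\|_p\le\varepsilon t$, stop with $L=T$.
> 3. *Rank cut.* If $\Phi>18t^2$, let $G=G(\widehat B/\tau)$ and $Z=\widehat G/(2\sqrt n)$. Replace $B$ by $B-\delta Z$.
> 4. *Reweight rows.* If $\|x\|_{p/2}>4V$, choose $e\ge0$ with $\|e\|_r=1$ and $\langle e,x\rangle=\|x\|_{p/2}$. Put $e'=(e+\mathbf1/n)/2$ and $\eta=V/(16n^3)$. Replace $u$ by $(1-\eta)u+\eta e'$.
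> 5. *Reweight columns.* If $\|y\|_{p/2}>4V$, update $w$ in the same way.
> 6. *Round.* Sample $P$ from Theorem 1.5 on $S=\{a:0<\pi_a<1\}$. Stop with the matrix $L$ defined by
> $$\widehat L=\sum_{a:\,\pi_a=1}s_a\xi_a\zeta_a^\top+\tau\sum_{a,b\in S}P_{ab}\,\xi_a\zeta_b^\top .$$
>
> **Output:** $L$.

Only Step 6 is random. The weights stay in $\mathcal W$ because $e'\in\mathcal W$ and $\eta<1$. Whenever the algorithm gets past Step 2, we have $\operatorname{rank}(B)>k$, and Lemma 4.2 gives
$$\tau V>\frac{\varepsilon t}{2n}.\tag{6}$$

### 6.1 Progress

Fix an optimal solution $L^*$.

**Lemma 6.2.** *Each cut decreases $\|B-L^*\|_F^2$ by at least $\delta^2$.*

*Proof.* Expanding the square, it suffices to show that $\|Z\|_F\le1$ and $\langle Z,B-L^*\rangle\ge\delta$.

In Step 1, $p^*\le2$ gives $\|Z\|_F\le1$. Also
$$\langle Z,B-L^*\rangle\ge\|B-A\|_p-\|A-L^*\|_p\ge\varepsilon t\ge\delta.$$

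In Step 3, all weights are at most $1$, so $\|\widehat G\|_F\le\|G\|_F\le2\sqrt n$. Let $\Delta=L^*-B$. Step 1 did not apply, so $\|\widehat\Delta\|_F\le\|\Delta\|_p\le3t$ by (3). By (1) and (4),
$$k\ge F(\widehat{L^*}/\tau)\ge k+V+\frac{\langle G,\widehat\Delta\rangle}\tau-\frac{9t^2}{\tau^2}.$$
Since $\tau^2V>18t^2$, this yields $\langle\widehat G,\Delta\rangle=\langle G,\widehat\Delta\rangle\le-\tau V/2$. By (6), $\langle Z,B-L^*\rangle\ge\tau V/(4\sqrt n)\ge\delta$. ∎

**Lemma 6.3.** *Each reweighting increases $\Phi$ by at least $\varepsilon^2t^2/(128n^5)$.*

*Proof.* By symmetry, consider Step 4. It multiplies $u_i$ by $1+h_i$, where $h_i=\eta(e_i'/u_i-1)$ and $|h_i|\le2n\eta$. Thus $\widehat B$ becomes $(I+H)\widehat B$, with $H_{ii}=\sqrt{1+h_i}-1$. We have $2H_{ii}=h_i-H_{ii}^2$ and $|H_{ii}|\le|h_i|$. Also $0\le u_ix_i\le1$. Hence (2) and (4) give
$$F\big((I+H)\widehat B/\tau\big)\ge k+V+2\sum_iH_{ii}u_ix_i-\|H\|_F^2\ge k+V+\sum_ih_iu_ix_i-2\|h\|_2^2 .$$
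Since $\langle e',x\rangle\ge\|x\|_{p/2}/2>2V$,
$$\sum_ih_iu_ix_i=\eta(\langle e',x\rangle-V)\ge\eta V.$$
On the other hand, $2\|h\|_2^2\le8n^3\eta^2=\eta V/2$.

Apply the maximum formula of Lemma 4.2 to the new state, with $\lambda$ equal to the old $\tau$. The new potential is at least
$$\tau^2\Big(V+\frac{\eta V}2\Big)=\Phi+\frac{(\tau V)^2}{32n^3}.$$
Now use (6). ∎

*Proof of Theorem 6.1.* Initially $\|B-L^*\|_F\le nt$, so by Lemma 6.2 there are at most $64n^5/\varepsilon^2$ cuts. A reweighting occurs only when $0\le\Phi\le18t^2$. By Lemma 6.3, at most $O(n^5/\varepsilon^2)$ reweightings occur consecutively. This bounds the number of iterations.

If the algorithm stops in Step 2, the conclusion holds with $\rho=0$.

Suppose it stops in Step 6. The set $S$ contains $k+1$, and $\sum_{a\in S}\pi_a=k-|\{a:\pi_a=1\}|$. So Theorem 1.5 applies, $\operatorname{rank}(L)\le k$, and $\mathbb EL=B$. Step 1 did not apply, so $\|A-B\|_p\le(1+\varepsilon)t$.

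For an entry $(i,j)$, put $f_a=\xi_a(i)/\sqrt{u_i}$ and $f'_a=\zeta_a(j)/\sqrt{w_j}$ for $a\in S$. Then
$$L_{ij}-B_{ij}=\tau f^\top(P-\Pi)f',\qquad\|f\|_v^2=x_i,\qquad\|f'\|_v^2=y_j.$$
The moment bound therefore holds with $\rho_{ij}=\tau\sqrt{x_iy_j/V}$. Finally, Steps 3–5 did not apply, so
$$\|\rho\|_p=\tau\sqrt{\|x\|_{p/2}\|y\|_{p/2}/V}\le4\sqrt\Phi\le17t.\qquad∎$$

### 6.2 Proof of Theorems 1.1 and 1.2

Compute the optimal Frobenius error $t_2$. If $t_2=0$, return $A$. Otherwise $t_2/n\le\mathrm{OPT}\le t_2$. Run Algorithm 1 for every $t=t_2(1+\varepsilon)^{-i}$ in this range, abandon runs that exceed the iteration bound, and keep the best result. One run has $\mathrm{OPT}\le t\le(1+\varepsilon)\mathrm{OPT}$, and we analyze that run.

Let $q=\min\{p,2\log_2n\}$. Let $\bar L$ be the average of $m$ independent samples of $L$, so that $\operatorname{rank}(\bar L)\le mk$. By Fact 3.2, each entry of $D=\bar L-\mathbb EL$ satisfies
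$$\|D_{ij}\|_{L^q}\lesssim\beta\rho_{ij},\qquad\beta=\sqrt{q/m}+q/m.$$
If $q=p$, summing $p$-th moments gives $\mathbb E\|D\|_p\lesssim\beta t$. If $q<p$, the same bound follows from
$$\mathbb E\|D\|_p\le\|\rho\|_p\;\mathbb E\max_{\rho_{ij}>0}\frac{|D_{ij}|}{\rho_{ij}}\lesssim t\,n^{2/q}\beta=2\beta t.$$
By Markov's inequality, with probability $0.995$,
$$\|A-\bar L\|_p\le(1+2\varepsilon+O(\beta))\,t.$$
Stopping the rejection sampler after polynomially many trials adds negligible failure probability.

Taking $m=\varepsilon=1$ proves Theorem 1.1. Taking $m=\lceil q/\varepsilon^2\rceil$ and rescaling $\varepsilon$ proves Theorem 1.2. ∎

**Remark 6.4 (Precision).** For rational input, polynomially many bits suffice. Indeed, $t\ge2^{-\operatorname{poly}}$, and in the analyzed run $\|B-A\|_F\le2nt$. On this region both $\|B-L^*\|_F^2$ and $\Phi$ are $2^{\operatorname{poly}}$-Lipschitz in the state, the latter by Lemma 4.2. With a backward-stable SVD, numerical errors amount to exponentially small perturbations of the state and the thresholds. These are negligible against the gain of $\varepsilon^2t^2/\operatorname{poly}(n)$ per step. Storing $L$ in factored form keeps its rank bound exact.

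## 7 Matching Hardness for $p>2$

We reduce from fitting a hyperplane to a set of points. For $R\in\mathbb R^{n\times d}$, let $\mu_p(R)=\min_{\|z\|_2=1}\|Rz\|_p$.

**Fact 7.1 ([GRSW16]).** For fixed $2<p<\infty$ and $\varepsilon>0$, it is NP-hard to approximate $\mu_p(R)$ within $\gamma_p-\varepsilon$.

Theorem 1.3 follows from this fact and the next identity.

**Lemma 7.2.** *Let $1\le p\le\infty$, $A=RR^\top$ and $k=d-1$. Then $\mathrm{OPT}=\mu_p(R)^2$.*

*Proof.* Write $\mu=\mu_p(R)$. If $\operatorname{rank}(R)<d$, both sides vanish, so assume $R$ has rank $d$. For a minimizing unit vector $z$, the matrix $R(I-zz^\top)R^\top$ has rank $d-1$ and error $\|Rz\|_p^2=\mu^2$.

Conversely, let $L$ have rank less than $d$. By Fact 3.4, there is a unit vector $z$ such that the $\ell_p$ distance from $Rz$ to the column space of $L$ equals $\|Rz\|_p\ge\mu$. By duality, some $a$ with $\|a\|_{p^*}=1$ satisfies $a^\top L=0$ and $a^\top Rz\ge\mu$. In particular $\|R^\top a\|_2\ge\mu$. Hölder's inequality in each column gives
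$$\|A-L\|_p\ge\|(A-L)^\top a\|_p=\|RR^\top a\|_p\ge\mu\|R^\top a\|_2\ge\mu^2.\qquad∎$$

## 8 Polynomial Hardness for $p<2$

We reduce from Balanced Complete Bipartite Subgraph, which is NP-complete [GJ79, problem GT24]. Describe the graph by its set of non-edges $\Omega\subseteq[N]\times[N]$. Given $1\le b<N$, the question is whether there are $I,J\subseteq[N]$ of size $b$ with $(I\times J)\cap\Omega=\emptyset$. We may assume $N$ is large.

Fix a small constant $\nu\in(0,1-p/2)$.

> **Reduction.**
>
> **Input:** $\Omega\subseteq[N]\times[N]$ and $b$.
>
> **Operations:**
> 1. Set $m=4\lceil N^{30/\nu}\rceil$ and $n=Nm$.
> 2. Let $W\in\mathbb R^{n\times n}$ consist of $m\times m$ blocks. The blocks indexed by $\Omega$ have independent $N(0,1/m)$ entries, and the others are zero.
> 3. Independently, let $K$ be $N^4$ times an $N\times N$ standard Gaussian matrix. Set $M=K\otimes I_m+W$.
>
> **Output:** $A=M^{-1}$ and $k=(N-b)m$.

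We first record that $M$ is well conditioned. Each row of the inverse of a square standard Gaussian matrix has norm distributed as $1/|g|$. So if the matrix has order at most $N$, its inverse has norm at most $N^2$ with probability at least $1-N^{-1/2}$.

Thus, with probability $1-o(1)$, the singular values of $K$ lie in $[N^2,N^5]$. Also with probability $1-o(1)$, every block of $W$ has norm at most $3$, and so $\|W\|_{\rm op}\le3N$. On these events,
$$\|A\|_{\rm op}\le1,\qquad\|M\|_{\rm op}\le2N^5.\tag{7}$$

### 8.1 Completeness

**Lemma 8.1.** *For a yes-instance, $\mathrm{OPT}^p\le N^2m$ with probability $1-o(1)$.*

*Proof.* Fix a solution $I,J$. By the bound above, with probability $1-o(1)$ the submatrix $K_{I,J}$ has an inverse whose entries have magnitude at most $1$.

Let $U_I,U_J\in\mathbb R^{n\times bm}$ be the coordinate inclusions of the corresponding blocks. Since $W$ vanishes on $I\times J$, we have $U_I^\top MU_J=K_{I,J}\otimes I_m$. Put
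$$E=U_J(K_{I,J}^{-1}\otimes I_m)U_I^\top.$$
Then $(A-E)MU_J=U_J-U_J=0$, so $\operatorname{rank}(A-E)\le n-bm=k$. The matrix $E$ has at most $N^2m$ nonzero entries, each of magnitude at most $1$. ∎

### 8.2 Soundness

**Lemma 8.2.** *For a no-instance, $\mathrm{OPT}^p>m^{2-p/2-\nu}$ with probability $1-o(1)$.*

The proof uses the following estimate. Let $D(Y)$ be the Frobenius distance from $Y$ to the matrices of rank at most $k+m/4$.

**Lemma 8.3.** *For a no-instance and any fixed $X\in\mathbb R^{n\times n}$,*
$$\Pr\big[D(W-X)\le N^{-4}\sqrt m\big]\le\exp\big(-m^2/(2N^8)\big).$$

We deduce Lemma 8.2 first.

*Proof of Lemma 8.2.* Let $\mathcal S$ be the set of matrices with at most $m^{2-\nu}$ nonzero entries, each a multiple of $m^{-1/2}$ of magnitude at most $m^{2/p}$. Then $\log|\mathcal S|=O_p(m^{2-\nu}\log m)$. For each $S\in\mathcal S$, fix an invertible $S'$ with $\|S'-S\|_F\le1$.

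Condition on $K$ and apply Lemma 8.3 with $X=S'^{-1}-K\otimes I_m$. Since $m^\nu\ge N^{30}$, a union bound shows that with probability $1-o(1)$,
$$D(M-S'^{-1})>N^{-4}\sqrt m\qquad\text{for all }S\in\mathcal S.\tag{8}$$

Assume (7) and (8). Suppose that $\operatorname{rank}(A-E)\le k$ and $\|E\|_p^p\le m^{2-p/2-\nu}$. Round each entry of $E$ toward zero to a multiple of $m^{-1/2}$, and call the result $S$. It has at most $m^{p/2}\|E\|_p^p\le m^{2-\nu}$ nonzero entries, so $S\in\mathcal S$. Since $|E_{ij}-S_{ij}|\le\min\{|E_{ij}|,m^{-1/2}\}$,
$$\|E-S\|_F^2\le m^{-(2-p)/2}\|E\|_p^p\le m^{1-\nu}.$$
Hence $\|E-S'\|_F\le2m^{(1-\nu)/2}$. Splitting off the top $m/4$ singular values gives
$$E-S'=\Delta_1+\Delta_2,\qquad\operatorname{rank}(\Delta_1)\le m/4,\qquad\|\Delta_2\|_{\rm op}\le4m^{-\nu/2}\le4N^{-15}.$$

Let $A'=A-\Delta_2$. By (7), $A'$ is invertible and
$$\|A'^{-1}-M\|_{\rm op}\le2\|M\|_{\rm op}^2\|\Delta_2\|_{\rm op}\le32N^{-5}.$$
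The matrix $A'-S'=(A-E)+\Delta_1$ has rank at most $k+m/4$. So does $A'^{-1}-S'^{-1}=A'^{-1}(S'-A')S'^{-1}$. Therefore $D(M-S'^{-1})\le32N^{-5}\sqrt{Nm}$, which contradicts (8) for large $N$. ∎

It remains to prove the estimate for a fixed $X$.

*Proof of Lemma 8.3.* Let $Y=W-X$ and $\eta=4N^{-4}$. Define
$$R=\eta^2(Y^\top Y+\eta^2I)^{-1},\qquad\Lambda=\eta^2(YY^\top+\eta^2I)^{-1},\qquad H=\eta^{-2}YR.$$
Then $0\preceq R,\Lambda\preceq I$ and $\|H\|_F\le\sqrt n/(2\eta)$. Differentiating the inverse, and using $I-\eta^{-2}YRY^\top=\Lambda$, gives
$$\frac{\partial H_{ij}}{\partial Y_{ij}}=\eta^{-2}\Lambda_{ii}R_{jj}-H_{ij}^2 .$$
For each Gaussian entry of $W$, integration by parts gives $\mathbb E[W_{ij}H_{ij}]=\frac1m\mathbb E[\partial H_{ij}/\partial Y_{ij}]$.

Let $\lambda_\alpha,r_\alpha\in[0,1]$ be the averages of the diagonal entries of $\Lambda$ and $R$ in block $\alpha$. Sum over the Gaussian entries and use $\mathbb E\|W\|_F\le N\sqrt m$ to get
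$$\mathbb E\sum_{(\alpha,\beta)\in\Omega}\lambda_\alpha r_\beta\le\frac{\eta^2}m\mathbb E\langle W,H\rangle+\frac{\eta^2}{m^2}\mathbb E\|H\|_F^2\le\frac{\eta N^{3/2}}2+\frac N{4m}.\tag{9}$$

Suppose $D(Y)\le\eta\sqrt m/2$. Then the squares of the smallest $(b-\frac14)m$ singular values of $Y$ sum to at most $\eta^2m/4$. Since $\eta^2/(\sigma^2+\eta^2)\ge1-\sigma^2/\eta^2$,
$$\sum_\alpha\lambda_\alpha=\sum_\beta r_\beta=\frac1m\sum_i\frac{\eta^2}{\sigma_i(Y)^2+\eta^2}\ge b-\frac12.$$
So at least $b$ of the $\lambda_\alpha$, and at least $b$ of the $r_\beta$, are at least $1/(2N)$. In a no-instance, some pair of these indices lies in $\Omega$. The sum on the left of (9) is then at least $1/(4N^2)$.

By Markov's inequality,
$$\Pr\big[D(Y)\le\eta\sqrt m/2\big]\le2\eta N^{7/2}+N^3/m<1/2.$$
Thus the median of $D(Y)$ is at least $2N^{-4}\sqrt m$. As a function of the standard Gaussians defining $W$, the distance $D(Y)$ is $m^{-1/2}$-Lipschitz. Fact 3.3 with $s=N^{-4}\sqrt m$ completes the proof. ∎

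### 8.3 Proof of Theorem 1.4

By Lemmas 8.1 and 8.2, with probability $1-o(1)$ the reduction separates the values of $\mathrm{OPT}$ by a factor
$$\big(m^{1-p/2-\nu}/N^2\big)^{1/p}=n^{1/p-1/2-O_p(\nu)}.$$

It suffices to compute each entry of $A$ to within $n^{-2/p}$. The error matrix then has $\|\cdot\|_p^p\le1$, and the inequality $|s+t|^p\le2(|s|^p+|t|^p)$ shows that the gap shrinks by at most a constant factor. By (7), this accuracy needs only $O_p(\log n)$ bits of each Gaussian. After scaling, the entries are polynomially bounded integers.

For small enough $\nu$, an $n^{1/p-1/2-\varepsilon}$-approximation would therefore decide Balanced Complete Bipartite Subgraph in randomized polynomial time. ∎
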